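\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\bB}{\mathbf B}
\allowdisplaybreaks

\begin{document}

\title[Non-uniqueness for Coulomb mean-field SDEs]{Non-uniqueness and failure of the mean-field limit for second order SDEs with Coulomb kernels and finite energy initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove non-uniqueness for the unforced three dimensional Vlasov--Poisson--Fokker--Planck system and for the associated mean-field SDE, with Coulomb or Newton interaction. Two distinct global solutions start from one compactly supported probability density, which is smooth away from a point and has finite energy and entropy. Both are smooth for positive times and satisfy the energy identity. The datum belongs to the critical Besov spaces in which small data are known to give a unique solution, and to $L^1_vL^p_x$ for every $p<9/4$, whereas the problem is locally well posed for $p>9/4$. The mean-field limit also fails. For $N$ particles sampled independently from this density, with a force cutoff at distance $N^{-c}$ and $c>0$ small, the empirical measure has two different limit points.

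\bigskip\noindent
\textbf{Keywords}: Mean-field SDEs, Vlasov--Poisson--Fokker--Planck system, non-uniqueness, propagation of chaos.

\noindent
\textbf{Mathematics Subject Classification}: 60H10, 35Q83, 35Q84, 35A02.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the second order mean-field SDE in $\R^3$
\begin{equation}\label{SDE}
\mathrm dX_t=V_t\dif t,\qquad \mathrm dV_t=(K*\rho_t)(X_t)\dif t+\sqrt2\dif W_t,\qquad (X_0,V_0)\sim f_0 .
\end{equation}
Here $\rho_t$ is the law of $X_t$ and $K(x)=\gamma x/|x|^3$, with $\gamma=1$ for Coulomb and $\gamma=-1$ for Newton interaction. The density of $(X_t,V_t)$ solves the Vlasov--Poisson--Fokker--Planck (VPFP) system
\begin{equation}\label{VPFP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=\Delta_vf,\qquad E=K*\rho,\qquad \rho=\int f\dif v .
\end{equation}
We show that an initial law of finite energy and entropy need not determine the solution, and that the particle approximation need not choose one.

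\subsection{Background and motivation}

Let $\zeta$ be a smooth radial probability density supported in $\{|x|\le1/2\}$. Put $\zeta_\eta=\eta^{-3}\zeta(\cdot/\eta)$ and $K_\eta=K*\zeta_\eta*\zeta_\eta$. Equation \eqref{VPFP} is meant to describe the particle system
\begin{equation}\label{PS}
\mathrm dX^i_t=V^i_t\dif t,\qquad \mathrm dV^i_t=\frac1N\sum_{j=1}^NK_{\eta_N}(X^i_t-X^j_t)\dif t+\sqrt2\dif W^i_t,
\end{equation}
with i.i.d.\ initial values of law $f_0$, as $N\to\infty$ and $\eta_N\to0$. For regular data the picture is satisfactory. Bounded data with enough velocity moments give a unique global solution \cite{Bo93}, and the mean-field limit holds with a polynomial cutoff \cite{CCS19,HLP20}. For rougher data of finite energy there are global weak solutions \cite{Vi91,CS95}.

Between these two theories lies the scaling
\begin{equation}\label{scal}
f\mapsto a^{7/2}f(at,a^{3/2}x,a^{1/2}v),
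\end{equation}
which preserves \eqref{VPFP}. Carrillo and Soler \cite{CS97} proved well-posedness for small measures in Morrey spaces. Hao, R\"ockner and Zhang \cite{HRZ} developed a general theory in which the regularity of the initial law compensates for the singularity of the kernel. To state their result for \eqref{VPFP}, write
\[
\|f\|_{(p,1)}=\int\|f(\cdot,v)\|_{L^p_x}\dif v,\qquad \|f\|_{\bB^s_p}=\sup_{j\ge0}2^{js}\|\mathcal R_jf\|_{(p,1)},
\]
where $\mathcal R_j$ is the Littlewood--Paley block for $|\xi_x|^{1/3}+|\xi_v|\sim2^j$. The first norm defines $L^1_vL^p_x$, and the critical spaces for \eqref{scal} are $\bB^{9/p-4}_p$. For $9/4<p<3$, probability densities that are small in $\bB_p^{9/p-4}$ give a unique global smooth solution \cite[Theorem 5.2]{HRZ}. Probability densities of any size in $L^1_vL^p_x$, $p>9/4$, give a unique local solution \cite[Theorem 3.17]{HRZ}.

Two questions arise. Are these restrictions needed for uniqueness, given that finite energy already suffices for existence? If uniqueness fails, does \eqref{PS} single out a physical solution? We answer yes to the first and no to the second.

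\subsection{Main results}

We use the notion of solution of \cite[Definition 1.1]{HRZ}.

\begin{definition}
A \emph{regular solution} is the family $(f(t))_{t\ge0}$ of time marginals of a weak solution of \eqref{SDE}, such that $f(t)\in C_b^\infty(\R^6)$ for $t>0$ and $\int_0^T\|E(t)\|_\infty\dif t<\infty$ for all $T$.
\end{definition}

By It\^o's formula, a regular solution solves \eqref{VPFP}. Its energy is
\[
\mathcal E(f)=\frac12\iint|v|^2f\dif x\dif v+\frac\gamma2\iint\frac{\rho(x)\rho(y)}{|x-y|}\dif x\dif y .
\]

\begin{theorem}[Non-uniqueness]\label{T1}
Let $\gamma=\pm1$. There is a compactly supported probability density $f_0\in C^\infty(\R^6\setminus\{0\})$ with
\begin{equation}\label{data}
f_0\in L^p\ \ (1\le p<\tfrac{12}7),\qquad f_0\in L^1_vL^p_x\ \ (1\le p<\tfrac94),\qquad f_0\in\bB^{9/p-4}_p\ \ (\tfrac94<p\le\infty),
\end{equation}
and there are two regular solutions $f^+,f^-$ with datum $f_0$ which differ at a sequence of times tending to zero. Both have the following properties.
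\begin{enumerate}[(i)]
\item {\bf (Scale-invariant bounds)} For $t>0$ and $9/4<p\le\infty$,
\[
\|E(t)\|_\infty\le Ct^{-1/2},\qquad\|\nabla E(t)\|_\infty\le Ct^{-2},\qquad\|f(t)\|_{(p,1)}\le C_p\,t^{(9/p-4)/2}.
\]
\item {\bf (Initial value)} For $1\le p<12/7$, $\|f(t)\|_{L^p}\le\|f_0\|_{L^p}$, and $f(t)\to f_0$ in $L^p$ as $t\downarrow0$.
\item {\bf (Energy identity)} $\mathcal E(f(t))=\mathcal E(f_0)+3t$ for all $t\ge0$.
\end{enumerate}
\end{theorem}

\begin{remark}
By \eqref{data}, $f_0$ has finite entropy and finite kinetic and potential energy. Thus uniqueness of finite energy solutions of \eqref{VPFP} and uniqueness in law for \eqref{SDE} both fail. The exponent $9/4$ above cannot be lowered. Nor can smallness in the critical spaces be dropped, even for short times.
\end{remark}

\begin{theorem}[Failure of the mean-field limit]\label{T2}
Let $f_0$ be the density of Theorem \ref{T1}. There is $c_0>0$ with the following property. Let $0<c\le c_0$, let $\eta_N=N^{-c}$, and let $\mu_N(t)$ be the empirical measure of \eqref{PS} with i.i.d.\ initial values of law $f_0$. Then there are two solutions $f^+\ne f^-$ as in Theorem \ref{T1} and two sequences $N_l^\pm\to\infty$ such that, for every $t\ge0$,
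\[
\mu_{N_l^\pm}(t)\to f^\pm(t)\quad\text{weakly, in probability.}
\]
In particular, the law of a single particle does not converge as $N\to\infty$.
\end{theorem}

\begin{remark}
The constant $c_0$ is very small, and we do not compute it. We prove nothing about the particle system without cutoff, or about the stable noises that are also treated in \cite{HRZ}.
\end{remark}

We now describe the construction. The datum is a sum of \emph{stages} $k=0,1,2,\dots$. They are essentially copies of one device under \eqref{scal}, acting at the times $\eps^{2k}$. Each stage holds one bit and passes it to the next larger stage.

A stage consists of two clouds. The light one, the \emph{probe}, focuses onto a very thin layer at time $\eps^{2k}$. The heavy one, the \emph{sheet}, is flat and very fast. At that same moment it contracts and expands again within its own plane. The field of a charged sheet jumps across the sheet. So the probe is kicked up or down, according to the side on which it focuses, by an amount that does not depend on how close it is. This is the amplification.

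The kick changes the dipole moment of the probe. The resulting far field is very weak, but it decides on which side the next probe focuses. All stronger forces on that probe are known in advance and are compensated for in the datum. Hence all kicks may point one way, or all the other way.

A cutoff blurs the sheets below some scale. The smallest unblurred stage then receives almost no signal, and its probe focuses on a default side. We let this side alternate with $k$.

\subsection{Related works}

For the collisionless Vlasov--Poisson system, non-uniqueness was recently proved in \cite{VPN}, by a construction that also uses beams active in disjoint time windows. With diffusion, bounded compactly supported data are covered by \cite{Bo93}, so a counterexample must be unbounded and must resist the smoothing at every scale. We know of no earlier one for \eqref{VPFP}.

For viscous fluids, non-uniqueness from large critical data was proposed by Jia and \v Sver\'ak \cite{JS15}. It was proved with an external force by Albritton, Bru\'e and Colombo \cite{ABC22}, building on work of Vishik \cite{Vis18}. Coiculescu and Palasek \cite{CP25} obtained it without a force, by passing a choice along a lacunary sequence of scales. Our proof shares that last idea and uses no unstable eigenvalue. A chain of collisions with no first member is a classical source of non-uniqueness for infinite particle systems \cite{La75}. Regularizations that alternate between two limits appear for transport equations in \cite{DG22}.

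For regular data, mean-field limits without cutoff have been obtained in \cite{BJS25,DJ26,FW26} and, for three dimensional Coulomb particles without noise on a short time interval, in \cite{HL26}. For the two dimensional viscous vortex model, finite entropy and a moment bound suffice for propagation of chaos \cite{FHM14}. Theorems \ref{T1} and \ref{T2} show that \eqref{VPFP} behaves differently. Our density bounds use the dispersion argument of Bardos and Degond \cite{BD85}, applied to each path of the noise. Section \ref{S6} adapts the $L^2$ estimates of Loeper \cite{Lo06} and Lazarovici \cite{Laz16}.

\subsection{Structure of the paper}

Section \ref{S2} collects three linear estimates. Section \ref{S3} constructs the datum. Section \ref{S4} bounds the solution of the regularized equation uniformly in the cutoff. Section \ref{S5} follows the bit through the stages and proves Theorem \ref{T1}. Section \ref{S6} proves Theorem \ref{T2}. Two technical proofs are given in the appendix.

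We write $x=(x_1,x')\in\R\times\R^2$, and likewise for $v$. A small number $\eps$ is fixed so that finitely many inequalities below hold. In Sections \ref{S2}--\ref{S5}, $C$ and $c$ are absolute constants, $C_\eps$ may depend on $\eps$, and
\[
A\lesssim B\quad\text{means}\quad A\le C|\log\eps|^CB .
\]
None of these constants depends on the cutoff or on the stage. Finally, $\tau=t-1$ and $\bar t=\max(1,t)$.

\section{Coulomb fields and linear kinetic equations}\label{S2}

By Newton's theorem,
\begin{equation}\label{ker}
K_\eta=K\ \text{ on }\{|x|\ge\eta\},\qquad|K_\eta(x)|\le\frac{C|x|}{(|x|+\eta)^3},\qquad|\nabla K_\eta(x)|\le\frac C{(|x|+\eta)^3}.
\end{equation}
We allow $\eta=0$, with $K_0=K$. For $\rho\ge0$ and $a>0$, let $[\rho]$ be the H\"older seminorm of order $1/4$, and put
\[
\|\rho\|_\eta=\min(\|\rho\|_\infty,\eta^{-3}\|\rho\|_1),\qquad\mathcal I_a\rho(x)=\int\frac{\rho(y)\dif y}{(|x-y|+\eta+a)^3}.
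\]

\begin{lemma}\label{Lfield}
Let $\rho\ge0$ have mass at most $\mu$.
\begin{enumerate}[(i)]
\item If $\|\rho\|_\eta\le D$, then $\|K_\eta*\rho\|_\infty\le CD^{2/3}\mu^{1/3}$ and $\mathcal I_a\rho\le CD\log(2+\mu/(Da^3))$.
\item $|\nabla K_\eta*\rho|\le C\mathcal I_a\rho+Ca^{1/4}[\rho]$.
\item Let $\rho,\tilde\rho\le D$ be the images of one measure under two maps that differ by at most $d$. Then
\[
\|K_\eta*(\rho-\tilde\rho)\|_\infty\le CDd\log(2+\mu/(Dd^3)),\qquad\|(K_\eta-K)*\rho\|_\infty\le CD\eta .
\]
\end{enumerate}
\end{lemma}

Next let $E(t,x)$ be a given bounded field, Lipschitz in $x$, and consider
\begin{equation}\label{lin}
\dot X=V,\qquad V_t=V_0+\int_0^tE(s,X_s)\dif s+\sqrt{2\nu}\,W_t .
\end{equation}

\begin{lemma}\label{Lsmooth}
Let $U$ be large, $\nu=U^{-3}$, and $\|E(s)\|_\infty\le Us^{-1/2}$ on $(0,t]$. If \eqref{lin} carries a measure of mass $\mu$ to $g(t)$, with spatial density $\rho_g(t)$, then
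\[
\|g(t)\|_{(\infty,1)}+t^{3/8}[\rho_g(t)]\le U^{30}\mu\,t^{-9/2}.
\]
\end{lemma}

Both lemmas are proved in the appendix. For a fixed path $W$, the flow of \eqref{lin} preserves volume. Hence, if the initial density is $g_0$, the spatial density along this path satisfies
\begin{equation}\label{fibre}
\rho(t,x)\le\|g_0\|_\infty|F|,
\end{equation}
where $F$ is the set of velocities of the trajectories that start in the support of $g_0$ and are at $x$ at time $t$. The next lemma bounds $|F|$.

\begin{lemma}\label{Ldisp}
Fix $W$, a point $x$ and times $t\ne t'$. Suppose that the trajectories through $(x,v)$, $v\in F$, at time $t$ stay in convex sets $S(s)$ between $t$ and $t'$, and lie in a set $\Sigma$ at time $t'$. Suppose also that
\[
\Big|\int_t^{t'}|s-t'|\sup_{S(s)}|\nabla E(s)|\dif s\Big|\le\frac14 .
\]
Then $|F|\le C|\Sigma|\,|t-t'|^{-3}$.
\end{lemma}

\begin{proof}
The difference $\xi$ of two such trajectories solves $\ddot\xi=A\xi$ with $|A|\le\sup_S|\nabla E|$ and $\xi(t)=0$. So $\xi(s)$ differs from $(s-t)\dot\xi(t)$ by at most $\frac14\sup|\xi|$. It follows that $|\xi(t')|\ge\frac23|t-t'||\dot\xi(t)|$. Thus $v$ is a Lipschitz function of the position at time $t'$, with constant $\frac32|t-t'|^{-1}$.
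\end{proof}

\section{Construction of the initial datum}\label{S3}

\subsection{Parameters and stages}

We work with the equation
\begin{equation}\label{reg}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=\nu\Delta_vf,\qquad E=K_\eta*\rho,
\end{equation}
for a density of any finite mass. The map $f\mapsto a^{-1}b^3f(at,bx,bv/a)$ multiplies the mass by $a^2b^{-3}$, the viscosity by $a^3b^{-2}$ and the cutoff by $b^{-1}$. So mass and viscosity can both be normalized to $1$ at the end. Put
\begin{equation}\label{par}
\begin{gathered}
r=\eps^{1/5},\qquad m=\eps^{200},\qquad\sigma=\eps^7m,\qquad\delta=\eps^{1/10}\sigma,\qquad\beta=\eps^{-1/10}\sigma,\\
U=\eps^{-3000},\qquad h=U^{-1/2},\qquad\nu=U^{-3},\qquad\Theta=U^{22}.
\end{gathered}
\end{equation}
The exponents are chosen generously. The signal between stages will have size $\sigma$, and $\delta$ is the thickness of the layers.

The \emph{units of stage $k$} are obtained by applying \eqref{scal} with $a=\eps^{2k}$. This leaves $\nu$ unchanged and replaces $\eta$ by $\eps^{-3k}\eta$, which we again call $\eta$. When studying one stage we use its units and relabel it as stage $0$. The other stages then have indices $j\ge-k$, and the scales of stage $j$ are
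\[
\begin{array}{c|c|c|c|c|c}
\text{time}&\text{length}&\text{velocity}&\text{mass}&E&\rho,\ \nabla E\\\hline
\eps^{2j}&\eps^{3j}&\eps^j&\eps^{5j}&\eps^{-j}&\eps^{-4j}
\end{array}
\]
A bound for a single cloud is stated in its own units, unless we say otherwise.

Fix smooth probability densities as follows: $\psi$ is even and supported in the unit ball of $\R^6$; $a_0$ is even and supported in $[-1,1]$; $b_0$ is supported in the unit disc and is a positive constant on the disc of radius $1/2$; $b_1$ is supported in the planar annulus $\{1\le|v'|\le2\}$. The probe and the sheet of stage $k$ (original index) have the \emph{profiles}
\begin{align*}
P(x,v)&=\frac m{\delta r^5}\,\psi\Big(\frac{x_1-1-6(-1)^k\delta}\delta,\frac{x'}r,\frac vr\Big),\\
H(x,v)&=\frac\eps{\delta rU}\,a_0\Big(\frac{x_1-1}\delta\Big)a_0\Big(\frac{v_1}r\Big)b_0(x')\,b_1\Big(\frac{v'}U\Big).
\end{align*}
Their masses are $m$ and $\eps U$. A point $(x,v)$ in the support of a profile is a \emph{label}. Its \emph{free path} is $X^\circ_t=x+\tau v$. The spatial densities of the freely moving clouds satisfy, for $t\le2$,
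\begin{equation}\label{free}
\rho^\circ_P\le\frac{Cm}{r^3(|\tau|+\delta)},\qquad\rho^\circ_H\le\frac{Cw(t)}\delta,\qquad w(t):=\frac{\eps U}{(1+U|\tau|)^2}.
\end{equation}
Note that $\int w\le2\eps$. We call $I=[1-h,1+h]$ the \emph{window} of the stage.

\subsection{Geometry}

For a path $X$ with a given label, put $Y=X-X^\circ$. The path is \emph{admissible} if $|Y_0|\le\eps$ and $|\dot Y_t|\le\eps^{1/2}\bar t^{1/2}$ for $t\le\Theta$. Let
\[
Q=\{|x-e_1|\le1/4\},\qquad S(t)=\{|x_1-1|\le2r\bar t^{3/2}\}.
\]

\begin{lemma}\label{Lgeo}
Admissible paths have the following properties in the units of stage $0$, as long as their own time is at most $\Theta$.
\begin{enumerate}[(i)]
\item Stage $0$ lies in $S(t)$, and its probe lies in $\{|x-e_1|\le3r\bar t^{3/2}\}$. For $t\le2$ its sheet lies in $\{U|\tau|-2\le|x'|\le2U|\tau|+2\}$.
\item Let $t\le2$. A stage $j\ge1$ lies in $\{|x_1|\le7r\}$, and its probe in $\{|x|\le10r\}$. A stage $j\le-1$ lies in $\{|x_1-\eps^{3j}|\le2r\eps^{3j}\}$, and its probe in $\{|x-\eps^{3j}e_1|\le3r\eps^{3j}\}$.
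\item If the sheet of stage $j\ge1$, or a part of it, moves on admissible paths, then its field $E_j$ satisfies, for any $\eta\ge0$,
\[
\int_{\eps^{2j}I}\sup_Q\big(|E_j|+|\nabla E_j|\big)\dif t\le C\eps^{1+4j}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $|Y_t|\le2\eps^{1/2}\bar t^{3/2}$, and (ii) is (i) rescaled. In (iii), the sheet has mass at most $\eps^{1+5j}U$. At its own time $1+\tau$, its distance from $Q$ is at least $c(1+\eps^{3j}U|\tau|)$. So the integral is at most $C\int\eps^{1+5j}U(1+\eps^{3j}U|\tau|)^{-2}\eps^{2j}\dif\tau\le C\eps^{1+4j}$.
\end{proof}

\subsection{The reference field and the datum}

Let $\bar E$ be the sum over all stages of the fields
\[
\one_{[0,\Theta]}(t)\,K*\rho_P^\circ+\one_I(t)\,K*\rho_H^\circ,
\]
each written in the units of its stage. This explicit field is used only on $[0,1-h]\times Q$. For a label of the probe, let $\bar Z=(\bar X,\bar V)$ solve
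\[
\ddot{\bar X}=\bar E(t,\bar X)\ \text{ on }[0,1-h],\qquad\bar Z_{1-h}=(X^\circ_{1-h},v),
\]
and put $\bar Y=\bar X-X^\circ$.

\begin{lemma}\label{Lref}
The path $\bar X$ stays in $Q$, and
\begin{equation}\label{ref}
\int_0^{1-h}\sup_Q|\nabla\bar E|\dif t\le\eps,\qquad|\dot{\bar Y}_t|\le C\eps^5,\qquad|\bar Y_t|\le C\eps^7\one_{t\le2\eps^2}+\eps^{190}.
\end{equation}
\end{lemma}

\begin{proof}
We estimate $\int_0^{1-h}\sup_Q(|\bar E|+|\nabla\bar E|)\dif t$. Only the sheets $j\ge1$ contribute. They act before time $2\eps^2$ and give at most $C\eps^5$, by Lemma \ref{Lgeo}(iii). The probes $j\ne0$ give at most $Cm(\sum_{j\ge1}\eps^{5j}+\sum_{j\le-1}\eps^{-j})$, by Lemma \ref{Lgeo}(ii). The probe $j=0$ gives $\lesssim mr^{-3}$, by \eqref{free} and Lemma \ref{Lfield}(i),(ii), since $[\rho_P^\circ]\le\eps^{-C}$. Now integrate backward from time $1-h$.
\end{proof}

All spatial derivatives of $\bar E$ are likewise integrable in time, uniformly on $Q$. So the map from a label to $\bar Z_0$ is smooth and preserves volume.

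\emph{The initial density of the probe is the image of $P$ under this map. The initial density of the sheet is the image of $H$ under $(x,v)\mapsto(x-v,v)$.} Let $g_k$ be the sum of these two densities for stage $k$, in the original units, and set
\[
f_0=\sum_{k\ge0}g_k .
\]
Each $g_k$ is smooth and bounded by $C_\eps\eps^{-7k}$. It is supported where $\frac12\eps^{3k}\le|x|\le C_\eps\eps^{3k}$ and $|v|\le C_\eps\eps^k$. Hence $f_0$ is compactly supported and smooth away from $0$. With $s=9/p-4$,
\[
\|g_k\|_{L^p}\le C_\eps\eps^{k(12/p-7)},\qquad\|g_k\|_{(p,1)}\le C_\eps\eps^{ks}.
\]
Bernstein's inequality gives $\|\mathcal R_jg_k\|_{(p,1)}\le C2^{j(5-s)}\|g_k\|_1$. Therefore
\[
2^{js}\|\mathcal R_jg_k\|_{(p,1)}\le C_\eps\min\big((2^j\eps^k)^s,(2^j\eps^k)^5\big).
\]
For $s<0$ the sum over $k$ is bounded uniformly in $j$. This proves \eqref{data}.

\section{Uniform estimates for the regularized equation}\label{S4}

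Fix $\eta>0$. Since $K_\eta$ is bounded and Lipschitz, \eqref{reg} has a unique global solution with datum $f_0$ \cite{Sz91}. Its field $E$ is deterministic, and each cloud is transported by \eqref{lin}. In the units of a stage, let
\[
G=\big\{\sqrt{2\nu}\,|W_t|\le U^{-1}\bar t^{1/2}\text{ for all }t\le\Theta\big\}.
\]
Since $\nu U^2=U^{-1}$, Gaussian tail bounds on dyadic time intervals give $\mathbb P(G^c)\le e^{-\sqrt U}$.

A \emph{core path} is a solution $Z=(X,V)$ of \eqref{lin} on $[0,\Theta]$ that starts from the initial point attached to a label and is driven by a path in $G$. For a cloud $B\in\{P,H\}$ we split the spatial density as
\[
\rho_B=\rho_B^{\rm c}+\rho_B^{\rm res}.
\]
The \emph{core} $\rho_B^{\rm c}$ is the contribution of the core paths for $t\le\Theta$, and it is zero for $t>\Theta$. We call a stage \emph{resolved} if $\eta\le\eps^8$ in its units.

\begin{proposition}\label{Pboot}
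In the units of every stage, the following hold.
\begin{enumerate}[\rm(B1)]
\item $\|E(t)\|_\infty\le Ut^{-1/2}$ for all $t>0$.
\item Core paths are admissible.
\item Core paths of the sheet satisfy $|Y_t|\le\eps^{300}$ for $t\le1+h$.
\item If the stage is resolved, core paths of the probe satisfy $|Z_t-\bar Z_t|\le\beta$ for $t\le1-h$.
\item $\int_1^\Theta(s-1)\sup_{S(s)}|\nabla E(s)|\dif s\le1/4$.
\end{enumerate}
\end{proposition}

The proof is a continuity argument. In the next three lemmas we assume (B1)--(B5) for all stages up to some original time $T$, and we consider only times up to $T$.

\subsection{Densities}

Put $\phi(t)=(|\tau|+\delta)^{-1}$ for $t\le2$ and $\phi(t)=t^{-5/2}$ for $t>2$.

\begin{lemma}\label{Ldens}
\begin{enumerate}[(i)]
\item $\rho_B^{\rm res}\le CU^{-2}\bar t^{-3}$.
\item $\rho_H^{\rm c}\le Cw/\delta$ for $t\le2$, and $\rho_H^{\rm c}\le U^{-1}t^{-3}$ for $t\ge2$.
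\item For a resolved stage, $\rho_P^{\rm c}\le Cm\eps^{-4/5}\phi$. For every stage, $\|\rho_P^{\rm c}\|_\eta\le\eps^{20}\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $t>\Theta$ use Lemma \ref{Lsmooth}, with $\mu\le U$. For $t\le\Theta$ and any fixed path $W$, the velocities of the cloud lie in a ball of radius $CU\bar t^{1/2}$, by (B1). So \eqref{fibre} gives $\rho_B^{\rm res}\le\mathbb P(G^c)U^C$.

For the other bounds we fix a path in $G$ and use \eqref{fibre}. Recall that $\|H\|_\infty\le C\eps/(\delta rU)$ and $\|P\|_\infty\le Cm/(\delta r^5)$. For $t>1$, (B5) allows us to apply Lemma \ref{Ldisp} with $t'=1$.

(ii) For $t\le2$, admissibility gives $|V_1|\le2r$, $|V'|\le3U$ and $|X'-\tau V'|\le2$. Thus $|F|\le Cr\min(U,|\tau|^{-1})^2$. At time $1$ the sheet lies in a set of volume $C\delta$, by (B3). So $|F|\le C\delta t^{-3}$ for $t\ge2$.

(iii) Suppose first that the stage is resolved. For $t\le2$ we have $|V|\le2r$, hence $|F|\le Cr^3$. This settles the case $|\tau|\le\delta$.

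Let $t>1+\delta$. By (B4), the positions at time $1$ satisfy $|y_1-1|\le2\beta$. Their components $y'$ lie in a disc of radius $Cr\min(\tau,1)$. Lemma \ref{Ldisp} gives $|F|\le C\beta r^2\min(\tau^{-1},\tau^{-3})$.

Let $t<1-\delta$. We apply Lemma \ref{Ldisp} to the noiseless flow of $\bar E$, with $t'=1-h$. For $v\in F$, the point $(x,v)$ is within $\beta$ of some $\bar Z_t$. By \eqref{ref}, its $\bar E$-trajectory stays within $C\beta$ of $\bar Z$. It therefore stays in $Q$ and ends in $\{|y_1-1|\le C\beta,\ |y'-x'|\le3r|\tau|\}$. Hence $|F|\le C\beta r^2|\tau|^{-1}$. Since $\beta/(\delta r^3)=\eps^{-4/5}$, the first claim follows.

If the stage is not resolved, then $\|\rho_P^{\rm c}\|_\eta\le m\eps^{-24}$ at all times. For $t\ge2$, Lemma \ref{Ldisp} with $|\Sigma|\le1$ also gives $\rho_P^{\rm c}\le\eps^{-9}t^{-3}$. Finally, $(m\eps^{-24})^{1/6}(\eps^{-9}t^{-3})^{5/6}\le\eps^{20}t^{-5/2}$.
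\end{proof}

\subsection{Fields}

Write $E=E^{\rm pr}+\sum_jE^{\rm sh}_j+E^{\rm neg}$. Here $E^{\rm pr}$ is the field of all probe cores. The term $E_j^{\rm sh}$ is the field of the core of sheet $j$ during its window, and is zero at other times. The rest, $E^{\rm neg}$, comes from the sheet cores outside their windows and from all the densities $\rho_B^{\rm res}$.

\begin{lemma}\label{LE}
We have
\begin{equation}\label{imp}
\int_0^t\|E^{\rm pr}\|_\infty\le\eps^{79}\sqrt t,\qquad\int_0^t\|E^{\rm neg}\|_\infty\le\eps^{350}\sqrt t,\qquad\int\|E^{\rm sh}_j\|_\infty\lesssim\eps^{1+j}.
\end{equation}
Moreover $\|E(t)\|_\infty\lesssim\eps Ut^{-1/2}$, $\|\nabla E(t)\|_\infty\le C_\eps t^{-2}$, and the integral in {\rm(B5)} is $\lesssim\eps$.
\end{lemma}

\begin{proof}
\emph{Step 1: the field.} Lemmas \ref{Lfield}(i) and \ref{Ldens} bound the fields of a probe core, of a sheet core outside $I$, and of a residual density by
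\[
C\eps^{80}\phi^{2/3},\qquad C\delta^{-2/3}U^{-1/3}|\tau|^{-4/3},\qquad CU^{-1}\bar t^{-2},
\]
respectively. Their time integrals are at most $C\eps^{80}$, $\eps^{360}$ and $CU^{-1}$. The same three numbers bound them for $t\le1/2$. If $b\le A$ on $[0,1/2]$ and $\int_0^\infty b\le A$, then
\[
\sum_j\int_0^t\eps^{-j}b(\eps^{-2j}s)\dif s\le CA\sqrt t .
\]
This gives the first two bounds in \eqref{imp}.

During $I$, the sheet core lies in $\{|x_1-1|\le2\delta,\ |x'|\le U\}$ by (B3), and its density is at most $Cw/\delta$. Integrating $|x-y|^{-2}$ over this slab gives $\|E_0^{\rm sh}(t)\|_\infty\lesssim w(t)$, which proves the third bound. At any time, at most one stage has its own time in $[1/2,2]$. Summing the pointwise bounds above gives $\|E(t)\|_\infty\lesssim\eps Ut^{-1/2}$.

\emph{Step 2: the gradient.} Apply Lemma \ref{Lfield}(ii) to the whole density $\rho_B$ of a cloud, and bound $[\rho_B]$ by Lemma \ref{Lsmooth}. For $t>\Theta$, the choice $a=t^{3/2}$ gives $|\nabla K_\eta*\rho_B|\le CU^{-2}t^{-3}$. For $t\le\Theta$, the choice $a=U^{-200}\min(1,t)^{20}$ gives
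\[
|\nabla K_\eta*\rho_B|\le C\mathcal I_a\rho^{\rm c}_B+C\mathcal I_a\rho_B^{\rm res}+CU^{-19}\bar t^{-4}.
\]
The logarithm in Lemma \ref{Lfield}(i) is then $\lesssim1+\log^+(1/t)$.

Set aside the term $\mathcal I_a\rho_H^{\rm c}$ for $t\in I$. By Lemma \ref{Ldens}, all other terms are bounded by a function $b(t)$ with $b\le C_\eps$ on $[1/2,2]$ and
\[
b\lesssim\eps^{20}\log\tfrac1t\ \ (t\le\tfrac12),\qquad\int_{1/2}^2b\lesssim\eps^{20},\qquad b\lesssim\eps^{20}t^{-5/2}\ \ (t\ge2).
\]
Here we used $\int_{|\tau|\ge h}w/\delta\le2/(\delta Uh)\le\eps^{20}$. The term set aside is $\lesssim w/\delta$ everywhere. It is at most $Cw$ where $|x_1-1|\ge1/2$, again by integrating over the slab. Summing over the stages gives $\|\nabla E(t)\|_\infty\le C_\eps t^{-2}$.

In (B5), the function $b$ of stage $j$ contributes at most
\[
\int_{\eps^{-2j}}^{\Theta\eps^{-2j}}tb(t)\dif t\lesssim\eps^{20}\min(\eps^j,1,\Theta\eps^{-2j}),
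\]
and the sum over $j$ is $\lesssim\eps^{20}$. The window of stage $0$ contributes $\lesssim h\eps/\delta\le\eps$, because of the factor $s-1$. At most $C$ other windows meet $[1,\Theta]$, and they belong to stages $j\le-1$. In the units of such a stage, $S(s)$ lies in $\{|x_1|\le1/2\}$ during the window. So each of them contributes at most $C\int w\le C\eps$.
\end{proof}

\subsection{Comparison with the reference field}

Let $D^*$ be the field of the core of probe $1$, minus the field that this core would generate if it moved on its free paths. The next lemma shows that $D^*$ is the only significant force not anticipated by $\bar E$.

\begin{lemma}\label{Lerr}
Suppose that stage $0$ is resolved. Then
\begin{equation}\label{err}
\sup_{[0,1-h]\times Q}|D^*|\lesssim\sigma,\qquad\int_0^{1-h}\sup_Q|E-\bar E-D^*|\dif t\lesssim r\sigma .
\end{equation}
Consequently, for core paths of probe $0$ and $t\le1-h$, we have $|Z_t-\bar Z_t|\lesssim\sigma$ and
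\begin{equation}\label{shift}
\Big|X_t-\bar X_t-\int_0^t(t-s)D^*(s,X_s)\dif s\Big|\lesssim r\sigma .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{imp}, $E^{\rm neg}$ contributes at most $\eps^{350}$. Multiplying each term of $\bar E$ by $\mathbb P(G)$ costs at most $e^{-\sqrt U}$. It remains to compare each core with the same measure moving on free paths. Every cloud to be compared, except probe $0$, is far from $Q$. For these we have $K_\eta=K$ and use the mean value theorem. All quantities are in the units of stage $0$.

\emph{Sheets $j\ge1$.} By (B3) and Lemma \ref{Lgeo}(iii), they contribute at most $\eps^{300}$.

\emph{Probes $j\ge1$.} Before time $1-h$, only the windows $i\ge1$ occur. So \eqref{ref} and \eqref{imp} give $|Y_t|\lesssim\eps^2$. The field difference on $Q$ is thus $\lesssim m\eps^{5j}\eps^2=\eps^{5(j-1)}\sigma$. The term $j=1$ is $D^*$, and the others sum to $\lesssim\eps^5\sigma$.

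\emph{Probes $j\le-1$.} These stages are resolved. By (B4) and \eqref{ref}, $|Y_t|\le C\eps^7\eps^{3j}$. The field difference is at most $Cm\eps^{5j}\eps^{7+3j}\eps^{-9j}=C\eps^{|j|}\sigma$.

\emph{Probe $0$.} By (B4) and \eqref{ref}, $|Y_t|\le C\eps^7\one_{t\le2\eps^2}+2\eps^{190}$. Use Lemma \ref{Lfield}(iii), with the density bounds \eqref{free} and Lemma \ref{Ldens}(iii), and with $\eta\le\eps^8$. The contribution is
\[
\lesssim m\eps^{-4/5}(\eps^9+\eps^{190}+\eps^8)\lesssim r\sigma .
\]

This proves \eqref{err}. Now $Z_0=\bar Z_0$, the noise is at most $U^{-1}$, and $\int\sup_Q|\nabla\bar E|\le\eps$. Gronwall's inequality gives $|Z-\bar Z|\lesssim\sigma$. Inserting this into the equation for $X-\bar X$ gives \eqref{shift}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pboot}]
For fixed $\eta$, the field $E$ is bounded, Lipschitz in $x$ and continuous in $t$. In the units of stage $k$, both $\|E\|_\infty$ and $\|\nabla E\|_\infty$ are at most $C_{\eps,\eta}\eps^k$. So for all large $k$, (B2), (B3) and (B5) hold at all times, and (B4) is void. Also, (B1) holds for small $t$. For the finitely many other stages, the quantities in (B2)--(B5) vary continuously in time, uniformly over core paths, apart from noise terms that are far smaller than the bounds. It is therefore enough to show that if (B1)--(B5) hold up to time $T$, then they hold up to $T$ with half the bounds.

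For (B1) and (B5) this is Lemma \ref{LE}, and for (B4) it is Lemma \ref{Lerr}. By \eqref{ref} and \eqref{imp}, $|\dot Y_t|\lesssim\eps\bar t^{1/2}$, which improves (B2).

For (B3), the sheet has $Y_0=\dot Y_0=0$, so
\[
|Y_t|\le\int_0^t(t-s)|E(s,X_s)|\dif s+2U^{-1},\qquad t\le1+h .
\]
The times $s\in I$ contribute $\lesssim h$, and $E^{\rm neg}$ contributes at most $2\eps^{350}$. During the window of a stage $j\ge1$, we have $|X'|\ge U/2$, while sheet $j$ lies in $\{|x'|\le U/4\}$. These sheets contribute at most $CU^{-1}$ in total. Finally, for $s\le1-h$ we have $|X'|\ge R:=U^{1/2}/2$. By Lemma \ref{Lgeo}, probe $j$ is then at distance at least $c\max(R,\eps^{3j})$. The probes contribute at most
\[
C\sum_j\eps^{5j}\max(R,\eps^{3j})^{-2}\le CR^{-1/3}\le C\eps^{500}.
\]
Hence $|Y_t|\le\eps^{340}$.
\end{proof}

The three lemmas now hold at all times. We record one more consequence. In its own units, the phase space density $f_B$ of a cloud satisfies
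\[
\|f_B(t)\|_{(\infty,1)}\le C_\eps\bar t^{-9/2}.
\]
For $t\ge1$ this is Lemma \ref{Lsmooth}. For $t\le1$ it follows from the velocity bound in the proof of Lemma \ref{Ldens}(i). Interpolate with the mass, and put $s=9/p-4<0$. In the original units,
\begin{equation}\label{Kato}
\|f(t)\|_{(p,1)}\le C_\eps\sum_{k\ge0}\eps^{ks}\min\big(1,(\eps^{2k}/t)^{(5-s)/2}\big)\le C_{\eps,p}\,t^{s/2}.
\end{equation}

\section{Non-uniqueness for the mean-field SDE}\label{S5}

\subsection{Transmission of the bit}

For a core path of a probe, define its \emph{kick}, in its own units, by
\[
J=\int_IE_0^{\rm sh}(s,X_s)\dif s .
\]
By \eqref{imp}, $|J|\lesssim\eps$. For the stage with original index $k$, let $\bar J_k$ be the integral of $J_1$ over the core paths, divided by $m$.

Before its window the probe is in $Q$. After it, no window occurs until time $(1-h)\eps^{-2}$. So \eqref{ref}, Lemma \ref{Lgeo}(iii) and \eqref{imp} give
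\begin{equation}\label{vel}
|\dot Y_t-J\one_{t>1}|\lesssim\eps^5\qquad\text{for }t\le(1-h)\eps^{-2},\ t\notin I .
\end{equation}

\begin{lemma}[Reading]\label{Lread}
If stage $k$ is resolved, then on its window the core paths of its probe satisfy $|X_1-1|\le2\beta$ and
\[
\Big|X_1-1-6(-1)^k\delta-\frac{\gamma\sigma}{3\eps}\bar J_{k+1}\Big|\le2\delta .
\]
\end{lemma}

\begin{proof}
The first bound follows from (B4). For the second we compute $D^*$. By \eqref{vel}, in the units of stage $k$ the displacement of a core path of probe $k+1$ satisfies $|Y_t-\eps Jt|\lesssim\eps^4$ for $t\le1-h$. That probe has mass $m\eps^5$ and lies within $10r$ of the origin, while $X_t$ lies within $3r$ of $e_1$. Since $-\nabla K(e_1)=\gamma\operatorname{diag}(2,-1,-1)$ and $m\eps^6=\sigma/\eps$,
\[
\Big|D_1^*(t,X_t)-\frac{2\gamma\sigma}\eps\,\bar J_{k+1}\,t\Big|\lesssim r\sigma .
\]
Insert this into \eqref{shift} at $t=1-h$, and use $\int_0^1(1-s)s\dif s=1/6$. The label satisfies $|x_1-1-6(-1)^k\delta|\le\delta$. All errors, including the motion during the window, are $\lesssim r\sigma=\eps^{1/10}\delta$.
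\end{proof}

\begin{lemma}[Switching]\label{Lkick}
Consider a core path of the probe of a resolved stage.
\begin{enumerate}[(i)]
\item If $\eta\le\delta$ and $\pm(X_1-1)\ge3\delta$ throughout $I$, then $\pm\gamma J_1\ge c\eps$.
\item In all cases, $|J_1|\lesssim\eps\beta/\eta+\eps^{90}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{Lfield}(iii), (B3) and Lemma \ref{Ldens}(ii), replacing $E^{\rm sh}_0$ by $K_\eta*\rho_H^\circ$ changes $J$ by $\lesssim\eps^{300}\int w/\delta+e^{-\sqrt U}$. This is at most $\eps^{90}$. During $I$, the free sheet lies in $\{|y_1-1|\le\frac32\delta\}$ and is symmetric about the plane $\{y_1=1\}$.

(i) The probe is at distance more than $\eta$ from the sheet, on one side of it. So $K_\eta=K$ there, and every part of the sheet contributes to $\pm\gamma J_1$ with a nonnegative sign. For $|\tau|\le1/(20U)$, the part of the sheet over $\{|y'|\le1/4\}$ is a stack of uniform discs, with total surface density $b_0(0)\eps U$. Since $|X'|\le1/8$ and $|X_1-1|\le2\beta$, each disc subtends a solid angle at least $\pi$ at $X$. These times therefore contribute at least $\pi b_0(0)\eps/10$.

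(ii) The first component of $K_\eta*\rho_H^\circ$ vanishes on $\{x_1=1\}$. Its gradient is at most
\[
Cw\int_{\R^2}(|z|+\eta)^{-3}\dif z\le Cw/\eta .
\]
Multiply by $|X_1-1|\le2\beta$ and integrate in time.
\end{proof}

In the original units, let
\[
\mathcal J_n=\big[\eps^{3n+2}\delta,\ \eps^{3n+1}\delta\big],\qquad n\ge0 .
\]
Fix a bounded Lipschitz function $\varphi(x,v)$ that vanishes for $x\notin Q$ and equals $v_1$ when $|x-e_1|\le1/8$ and $|v|\le1$.

\begin{proposition}\label{Pbit}
Let $\eta\in\mathcal J_n$ and $0\le k\le n$. In the units of stage $k$,
\[
(-1)^n\gamma\iint\varphi f(2)\dif x\dif v\ge cm\eps .
\]
\end{proposition}

\begin{proof}
In the units of stage $n+1$ we have $\eps^{-1}\delta\le\eta\le\eps^{-2}\delta$. This stage is resolved, and Lemma \ref{Lkick}(ii) gives $|\bar J_{n+1}|\lesssim\eps^{9/5}$. The signal $\sigma\bar J_{n+1}/\eps$ is thus $\lesssim\eps^{7/10}\delta$. By Lemma \ref{Lread}, probe $n$ satisfies $(-1)^n(X_1-1)\ge3\delta$ on its window.

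For each $k\le n$ we have $\eta\le\delta$ in the units of stage $k$. So Lemma \ref{Lkick}(i) gives
\begin{equation}\label{bit}
(-1)^n\gamma J_1\ge c\eps\quad\text{on all core paths of probe }k
\end{equation}
for $k=n$. Suppose that \eqref{bit} holds for $k+1$. Then Lemma \ref{Lread} gives
\[
(-1)^n(X_1-1)\ge c\sigma/4-8\delta\ge3\delta
\]
for probe $k$, and Lemma \ref{Lkick}(i) gives \eqref{bit} for $k$. So \eqref{bit} holds for all $k\le n$.

At time $2$, the only core that meets $Q$ is that of probe $k$, by Lemma \ref{Lgeo}. On it $\varphi=V_1$. The residual densities put mass at most $CU^{-2}$ in $Q$, by Lemma \ref{Ldens}(i). Since $\int v_1P=0$, the claim follows from \eqref{vel} and \eqref{bit}.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{S52}

Normalize the mass and the viscosity to $1$, and rescale the intervals $\mathcal J_n$ accordingly. Choose any $\eta_n\in\mathcal J_n$ for large $n$. Let $Z^n$ solve \eqref{SDE} with kernel $K_{\eta_n}$, and let $f^n$ and $E^n$ be its density and field. By (B1), Lemma \ref{LE} and \eqref{Kato}, the bounds in (i) hold uniformly in $n$. In particular,
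\begin{equation}\label{mom}
|V^n_t-V^n_s-\sqrt2(W_t-W_s)|\le C|\sqrt t-\sqrt s|,
\end{equation}
so the laws of $(Z^n,W)$ are tight on path space.

Take a convergent subsequence of the even $n$, and another of the odd $n$. Call the time marginals of the two limits $f^+$ and $f^-$. By Proposition \ref{Pbit}, they differ at the time corresponding to $2\eps^{2k}$, for every $k\ge0$.

Let $f$ be either limit. For $t>0$, the densities $\rho^n(t)$ converge weakly and are bounded in $L^1\cap L^\infty$. Hence $E^n(t)\to E(t)=K*\rho(t)$ pointwise. The convergence is locally uniform, because the fields are equi-Lipschitz. Since $\|E^n(t)\|_\infty\le Ct^{-1/2}$, dominated convergence shows that the limit process solves \eqref{SDE}. The bounds in (i) pass to the limit.

The flows preserve volume for each path of the noise, so $\|f^n(t)\|_{L^p}\le\|f_0\|_{L^p}$. The same holds for $f$. As $t\downarrow0$, $f(t)\to f_0$ weakly as measures. Uniform convexity gives strong convergence in $L^p$ for $1<p<12/7$, and tightness gives it in $L^1$. This proves (ii).

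For the regularized equation, It\^o's formula gives the energy identity with the mollified potential. The kinetic energy converges by \eqref{mom}. The potential energy converges because $\rho^n(t)$ is bounded in $L^1\cap L^2$ for each fixed $t\ge0$. This proves (iii).

It remains to prove smoothness. Let $P_t$ be the semigroup of $\Delta_v-v\cdot\nabla_x$. For $t>t_0>0$,
\[
f(t)=P_{t-t_0}f(t_0)-\int_{t_0}^tP_{t-s}\operatorname{div}_v(Ef)(s)\dif s .
\]
By \cite[Section 2]{HRZ}, $\|P_s\operatorname{div}_vg\|_{\bB_\infty^{a+1/2}}\le Cs^{-3/4}\|g\|_{\bB_\infty^a}$ for $s\le1$. By (i), $Ef$ is bounded in $L^1_vL^\infty_x\subset\bB^0_\infty$, locally in $t>0$. If $f\in\bB^a_\infty\cap L^1$ with $a>0$, then $E$ is H\"older--Zygmund of order $a/3$ in $x$, and so $Ef\in\bB^a_\infty$. By induction, $f(t)\in\bigcap_a\bB^a_\infty\subset C_b^\infty$ for all $t>0$. Together with \eqref{data}, this completes the proof. \qed

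\section{Application to the particle system}\label{S6}

\begin{proof}[Proof of Theorem \ref{T2}]
Mass and viscosity are now $1$, and constants may depend on $\eps$. Let $\eta=N^{-c}$, and let $\rho$ and $E$ belong to the regularized equation with this cutoff. Let $\tilde Z^i$ be the independent solutions of the regularized mean-field SDE with the same initial values and Brownian motions as in \eqref{PS}. Put $s=t+\eta^{3/2}$. Lemma \ref{LE}, \eqref{Kato} and the trivial bound $C\eta^{-3}$ give
\begin{equation}\label{lip}
\|\nabla E(t)\|_\infty+\|\zeta_\eta*\rho(t)\|_\infty\le Cs^{-2}.
\end{equation}

Let $\xi_i=X^i-\tilde X^i$ and
\[
d^2=\frac1N\sum_i|\xi_i|^2,\qquad e^2=\frac1N\sum_i|\dot\xi_i|^2,\qquad\lambda_\theta=\frac1N\sum_i\delta_{\tilde X^i+\theta\xi_i}\quad(0\le\theta\le1).
\]
Define the sampling error
\[
\Xi(t)=\|K_\eta*(\lambda_0-\rho)\|_\infty+\|\zeta_\eta*(\lambda_0-\rho)\|_\infty .
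\]
Independence and the embedding $H^2\subset L^\infty$ give $\mathbb E\,\Xi(t)^2\le C\eta^{-7}/N$. Since $\zeta_\eta$ has Lipschitz constant $C\eta^{-4}$,
\[
\|\zeta_\eta*\lambda_\theta\|_\infty\le D:=Cs^{-2}+\Xi+C\eta^{-4}d .
\]
We split
\[
\ddot\xi_i=\big[E(X^i)-E(\tilde X^i)\big]+K_\eta*(\lambda_1-\lambda_0)(X^i)+K_\eta*(\lambda_0-\rho)(X^i).
\]
For the middle term,
\[
K_\eta*(\lambda_1-\lambda_0)=-\int_0^1\zeta_\eta*\nabla K*j_\theta\dif\theta,\qquad j_\theta=\frac1N\sum_i\xi_i\,\zeta_\eta(\cdot-\tilde X^i-\theta\xi_i).
\]
By the Cauchy--Schwarz inequality, $\|j_\theta\|_2^2\le Dd^2$ and $\int|\zeta_\eta*g|^2\dif\lambda_1\le D\|g\|_2^2$ for every $g$. Convolution with $\nabla K$ is bounded on $L^2$. So the middle term has quadratic mean at most $CDd$. With \eqref{lip}, we get $d'\le e$ and $e'\le CDd+\Xi$.

Fix $T$ and put $q=e+d/s$. As long as $q\le\eta^4$ and $t\le T$,
\[
q'\le\big(C/s+C_T(1+\Xi)\big)q+\Xi,\qquad q(0)=0 .
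\]
If $c<1/14$, then $\int_0^T\Xi\le N^{-1/4}$ with probability tending to one. On this event, Gronwall's inequality gives $q\le C_T\eta^{-C_1}N^{-1/4}$, with $C_1$ independent of $T$. Choose $c_0<1/14$ with $c_0(C_1+4)<1/4$. For large $N$ the condition $q\le\eta^4$ then persists up to $T$, so $\sup_{t\le T}q\to0$ in probability. By the law of large numbers for the $\tilde Z^i$, the difference between $\mu_N(t)$ and the solution with cutoff $\eta_N$ tends weakly to zero in probability.

Finally, $\eta_N\to0$ and $\eta_{N+1}/\eta_N\to1$, while the endpoints of $\mathcal J_n$ have the fixed ratio $\eps$. So for each large $n$ there is an $N$ with $\eta_N\in\mathcal J_n$. Apply Section \ref{S52} to these cutoffs. It gives one subsequence with limit $f^+$ and another with limit $f^-$. The law of one particle is $\mathbb E\mu_N(t)$, which gives the last assertion.
\end{proof}

\appendix
\section{Proofs of the technical lemmas}

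\begin{proof}[Proof of Lemma \ref{Lfield}]
(i) If $\|\rho\|_\infty\le D$, split both integrals at $|x-y|=(\mu/D)^{1/3}$. If $\|\rho\|_1\le D\eta^3$, bound the two kernels by $C\eta^{-2}$ and $\eta^{-3}$.

(ii) It is enough to treat $\eta>0$. The region $|x-y|>a$ contributes at most $C\mathcal I_a\rho(x)$. In the region $|x-y|\le a$, replacing $\rho(y)$ by $\rho(x)$ costs $Ca^{1/4}[\rho]$. By the divergence theorem and \eqref{ker},
\[
\Big|\int_{|z|\le a}\nabla K_\eta\dif z\Big|\le\frac{Ca^3}{(a+\eta)^3}.
\]
Finally, $\rho(x)$ exceeds its average over the ball of radius $a$ by at most $a^{1/4}[\rho]$.

(iii) Let $y$ and $\tilde y$ be the two images of a point. The points with $|x-y|\le2d$ have $|x-\tilde y|\le3d$, and contribute at most $CDd$. For the others, $|K_\eta(x-y)-K_\eta(x-\tilde y)|\le Cd(|x-y|+d)^{-3}$, and we use (i). The last bound holds because $K_\eta-K$ is supported in $\{|z|\le\eta\}$ and bounded by $C|z|^{-2}$.
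\end{proof}

\begin{proof}[Proof of Lemma \ref{Lsmooth}]
By the scaling \eqref{scal} we may take $t=1$. Put $A=2U$ and $\theta=\nu/A^2$, so that $|E|\le A$ on $[1-\theta,1]$. Let $p_s(z_0,z)$ be the Gaussian transition density of \eqref{lin} with $E=0$, and let $\hat p_s$ be the same density with $2\nu$ in place of $\nu$. Then
\[
p_s\le C\hat p_s,\qquad|\nabla_{v_0}p_s|\le C(\nu s)^{-1/2}\hat p_s,\qquad\|\hat p_s(z_0,\cdot)\|_{(\infty,1)}\le C(\nu s^3)^{-3/2}.
\]
Iterate Duhamel's formula from time $1-\theta$, and use the Chapman--Kolmogorov identity for $\hat p$. The transition density of \eqref{lin} over a time $s\le\theta$ is then at most
\[
C\hat p_s\sum_{n\ge0}\frac{(CA\sqrt{s/\nu})^n}{\Gamma(1+n/2)}\le C\hat p_s .
\]
Hence $\|g(s)\|_{(\infty,1)}\le M:=C\mu(\nu\theta^3)^{-3/2}$ for $1-\theta/2\le s\le1$.

Apply Duhamel's formula once more on this interval. The kernels $p_s$ and $\nabla_{v_0}p_s$ vary in $x$ on the scale $(\nu s^3)^{1/2}$. Taking the H\"older seminorm in $x$ therefore costs a factor $C(\nu s^3)^{-1/8}$, and
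\[
[\rho_g(1)]\le CM(\nu\theta^3)^{-1/8}+CAM\int_0^\theta(\nu s)^{-1/2}(\nu s^3)^{-1/8}\dif s\le CM(\nu\theta^3)^{-1/8}.
\]
Since $\nu\theta^3=U^{-18}/64$, both bounds are at most $C\mu U^{117/4}$.
\end{proof}

\end{document}
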